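\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{packetbox}{The packet criterion}
\newtheorem*{supportbox}{The support theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\D}{\mathsf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
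\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Observability up to the Rayleigh scale]{Uniform observability for waves in random media:\\ geometric control up to the Rayleigh scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cL_\eps=-\dv(A(x/\eps)\nabla)$ on a smooth bounded domain of $\R^d$, $d\ge2$, where $A$ is a random coefficient field of arbitrary contrast that depends locally on independent variables. We prove that the geometric control condition for the homogenized operator implies uniform boundary or interior observability, with overwhelming probability, for all waves with eigenvalues at most $\eps^{-2d/(d+1)+\delta}$. The exponent $2d/(d+1)$ is optimal: in a fixed Bernoulli medium the estimate fails at $\eps^{-2d/(d+1)-\delta}$. The main input is a Rellich identity for spectral packets. It comes from a matrix concentration inequality, which shows that translating the medium hardly changes the resolvent.
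\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^d$, $d\ge2$, be a bounded connected domain with smooth boundary, and let
\[
 \cL_\eps=-\dv\big(A(x/\eps)\nabla\big),\qquad 0<\eps<1,
\]
with Dirichlet boundary conditions. The matrix $A(y)=A(y,\omega)$ is a measurable function of an i.i.d.\ family $\omega=(\omega_z)_{z\in\Z^d}$ with values in a Polish space. For every $\omega$ it is real and symmetric, and
\begin{gather}
 \kappa|\xi|^2\le A(y)\xi\cdot\xi\le\kappa^{-1}|\xi|^2,\qquad |A(y)-A(y')|\le M|y-y'|,\label{eq:ell}\\
 A(y+z,\omega)=A(y,\omega_{\cdot+z}),\qquad A(y,\omega)\text{ depends only on }(\omega_z)_{|z-y|\le r_0}.\label{eq:loc}
\end{gather}
Smoothed random checkerboards and Poisson inclusions are examples. The contrast need not be small. We write $\widehat A$ for the homogenized matrix.

Let $\cA_{\eps,N}$ be the span of the eigenfunctions of $\cL_\eps$ with eigenvalues at most $N$. We consider the waves
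\begin{equation}\label{eq:wave}
 \pa_t^2u_\eps+\cL_\eps u_\eps=0,\qquad (u_\eps,\pa_tu_\eps)|_{t=0}\in\cA_{\eps,N}\times\cA_{\eps,N},
\end{equation}
with energy $\mathcal E_\eps=\int_\Om\big(A(x/\eps)\nabla u_\eps\cdot\nabla\bar u_\eps+|\pa_tu_\eps|^2\big)$. They are observed on open sets $\Gamma\subset\pa\Om$ and $\cO\subset\Om$, one of which may be empty. The estimate of interest is
\begin{equation}\label{eq:obs}
 c\,\mathcal E_\eps\le\frac1T\int_0^T\Big(\int_\Gamma|\nabla u_\eps|^2\,d\sigma+\int_\cO|\pa_tu_\eps|^2\,dx\Big)dt\le C\,\mathcal E_\eps .
\end{equation}
We ask: \emph{in a disordered medium, what is the largest cutoff $N$ for which \eqref{eq:obs} holds uniformly in $\eps$?}

For fixed coefficients, observability is dual to exact controllability \cite{Lions}, and it is governed by the geometric control condition of Bardos, Lebeau, and Rauch \cite{BLR}. We impose this condition on the homogenized operator. Call $(x,\xi)$, with $x\in\pa\Om$, an \emph{escape point} if $x+t\widehat A\xi\notin\overline\Om$ for some arbitrarily small $t$ of either sign. We assume:
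\begin{equation}\tag{GCC}
 \parbox{0.8\textwidth}{every complete generalized ray of $\pa_t^2-\dv(\widehat A\nabla)$ in $\overline\Om$ enters $\cO$ or meets an escape point over $\Gamma$.}
\end{equation}
Generalized rays are understood as in \cite{BLR,BDL}. The condition always holds for $\Gamma=\pa\Om$, because a ray without escape points is a straight line.

The uniform problem has been studied for periodic media. A cutoff is necessary \cite{ABR}. The scale $\eps^{-2}$ was reached by Castro in dimension one \cite{Castro}, and by Lebeau for an oscillating density with interior observation \cite{Lebeau}. For an oscillating principal part in $d\ge2$ and $\Gamma=\pa\Om$, Lin and Shen \cite{LS} obtained $N\lesssim\eps^{-1/2}$. Geng, Wang, and Wang \cite{GWW}, building on \cite{KLS}, reached $\eps^{-1}$ by means of spectral packets, and Huang and Zhuge \cite{HZ} reached $\eps^{-4/3}$.

Disorder brings in another scale. A wave of frequency $\mu$ sees a microstructure of size $k=\eps\mu$, measured in wavelengths. Rayleigh's law predicts that it loses its direction after about $k^{-d}$ wavelengths, while $\Om$ is about $\mu$ wavelengths wide. The two lengths agree when $\mu^2=\eps^{-2d/(d+1)}$. Two-scale expansions stop well before this point: even in $\R^d$, they follow a wave for at most about $k^{-d/2}$ periods \cite{BG,DGR}; see also \cite{DG}. We show that Rayleigh's exponent is the true threshold for \eqref{eq:obs}.

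\begin{theorem}\label{thm:main}
Assume \eqref{eq:ell}, \eqref{eq:loc}, and \textup{(GCC)}, and let $\delta>0$. There are deterministic constants $c,C,T_0>0$ and $C_p$, $p\ge1$, with the following property. For every $\eps$ and $p$, with probability at least $1-C_p\eps^p$, the estimate \eqref{eq:obs} holds for all solutions of \eqref{eq:wave} whenever
\[
 N\le\eps^{-\frac{2d}{d+1}+\delta},\qquad T\ge T_0 .
\]
\end{theorem}

For the converse we take independent fair variables $\omega_z\in\{0,1\}$, a nonzero radial Lipschitz function $\varphi\ge0$ with compact support, and
\begin{equation}\label{eq:bern}
 A(y)=\Big(1+\sum_{z\in\Z^d}\omega_z\varphi(y-z)\Big)I .
\end{equation}

\begin{theorem}\label{thm:sharp}
Let $A$ be given by \eqref{eq:bern}, let $B\Subset\Om$ be a ball, and let $N=\eps^{-\frac{2d}{d+1}-\delta}$ with $\delta>0$. There is $\beta>0$ such that, with probability tending to $1$ as $\eps\to0$, some solution of \eqref{eq:wave} of energy $1$ satisfies
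\[
 \|\pa_tu_\eps(t)\|_{L^2(\Om\setminus B)}\le(1+t)\eps^\beta\qquad\text{for all }t\ge0 .
\]
If $\cO\cap B=\emptyset$, then for any $\Gamma$ and any fixed $c,C,T>0$, the probability that \eqref{eq:obs} holds for all solutions of \eqref{eq:wave} tends to $0$.
\end{theorem}

\begin{remark}
We know of no earlier uniform observability estimate with a growing cutoff in a random medium. Theorem~\ref{thm:main} also allows observation on part of the boundary, which is left open in \cite{GWW}. Periodic media satisfy \eqref{eq:loc} trivially, and $2d/(d+1)>4/3$ for $d\ge3$. The optimality of the exponent, however, is an effect of disorder.
\end{remark}

\begin{remark}
We do not treat the endpoint $\delta=0$, and $T_0$ is not the optimal geometric time. For $\Gamma=\emptyset$, Theorem~\ref{thm:sharp} disproves the lower bound in \eqref{eq:obs}. For $\Gamma\ne\emptyset$, it shows that the two bounds cannot both hold.
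\end{remark}

Let $P_{\eps,N}$ be the spectral projection onto $\cA_{\eps,N}$. Duality gives the following control statement.

\begin{corollary}\label{cor:control}
Suppose that $\cO=\emptyset$. On the event of Theorem~\ref{thm:main}, for every $(\theta_0,\theta_1)\in L^2(\Om)\times H^{-1}(\Om)$ there is a Dirichlet control $g_\eps$, supported in $\overline\Gamma\times[0,T]$, such that the wave $v_\eps$ with these data satisfies $P_{\eps,N}v_\eps(T)=P_{\eps,N}\pa_tv_\eps(T)=0$, and
\[
 \|g_\eps\|_{L^2(\Gamma\times(0,T))}\le CT^{-1/2}\big(\|\theta_0\|_{L^2}+\|\theta_1\|_{H^{-1}}\big).
\]
\end{corollary}

Let us describe the proof. As in \cite{GWW,HZ}, it is enough to estimate spectral packets. Near the Rayleigh scale, two-scale expansions no longer describe these packets on the whole domain, so we use homogenization only across one wavelength. What carries information further is conservation of momentum. In a periodic medium, a lattice translate of a solution is again a solution; Kenig and Shen \cite{KS} used this fact to obtain Rellich estimates. In a random medium only the law is invariant. However, if $G$ is the resolvent at spectral resolution $\eta$, in units of the wavelength, we prove, up to small losses, that
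\[
 \|G-\E G\|\lesssim\eta^{-1}\big((k^d/\eta)^{1/2}+k^\alpha\big).
\]
Hence a translate of a packet is close to a packet of the same medium. Green's identity between the two yields a Rellich identity. That identity bounds the local density of states, which is what the concentration estimate needs, and an induction on $\eta$ closes the argument. The same Green identity gives the transport equation of G\'erard and Leichtnam \cite{GL}, to which we apply the support theorem of Burq, Dehman, and Le Rousseau \cite{BDL}.

Two ideas are borrowed from the work of Black, Drogin, and Hern\'andez on the weakly disordered Anderson model \cite{BDH,Her}: matrix concentration to reach the kinetic scale, and $L^p$ resolvent bounds to go slightly beyond it. Here there is no small coupling constant, and the boundary has to be treated.

Section~\ref{sec:inputs} collects the elliptic and probabilistic inputs. Section~\ref{sec:rellich} proves the Rellich identity and the concentration estimate. Section~\ref{sec:obs} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:control}, and Section~\ref{sec:sharp} that of Theorem~\ref{thm:sharp}.

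\section{Elliptic and probabilistic inputs}\label{sec:inputs}

After a linear change of variables, we may assume that $\widehat A=I$ and that the first eigenvalue of $\cL_\eps$ is at least $4$. The lattice $\Z^d$ becomes a lattice $\mathcal Z$. We measure lengths in wavelengths and set
\[
 U=R\Om,\qquad L=-\dv(A(x/k)\nabla),\qquad S=(L+1)^{-1},\qquad S_0=(1-\Delta)^{-1},
\]
with Dirichlet conditions on $\pa U$. Here $k$ is small and $1\le R\le k^{-2d}$. In the application, $R=\mu$ and $k=\eps\mu$. We write $A$ for $A(x/k)$ when no confusion can arise. Constants are independent of $k$, $R$, and $\omega$. Let $n$ be the outer normal and $U(y,r)=U\cap B(y,r)$. Let $\rho$ be a smooth function on $\overline U$, comparable to the distance to $\pa U$, equal to it where $\rho\le cR$, and satisfying $|\nabla^j\rho|\le C_jR^{1-j}$.

An event is \emph{overwhelming} if its complement has probability $O(k^p)$ for every $p$, uniformly in all other parameters. An intersection of $k^{-C}$ such events is overwhelming. We write $X\prec Y$ if, for every $\beta>0$, we have $|X|\le k^{-\beta}Y$ on an overwhelming event. When the inequality involves arbitrary functions, the event does not depend on them. All random variables below have moments of polynomial size in $1/k$, so such bounds pass to expectations.

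Fix a small $c_*>0$. A \emph{weight} is a function $w>0$ with $w(x)\le Ce^{c_*|x-y|}w(y)$; it is comparable to a function satisfying $|\nabla w|\le c_*w$. Let $\|\cdot\|$ be the norm of $L^2(U)$ or the operator norm. Put $\|u\|_w=\|w^{1/2}u\|$, and let $\|u\|_{j,w}$ be the corresponding $H^j$ norm. For $w=e^{-c_*|\cdot-y|}$ we write $\|u\|_{(y)}$. We shall also use
\[
 w_y=(1+|x-y|)^{-1},\qquad w_\pa=e^{-2\sqrt{1+\rho}},\qquad w_*=(1+\rho)^{-3/2}w_\pa .
\]
Energy estimates, Gaussian heat kernel bounds, and hole filling give, for some $\alpha>0$,
\begin{gather}
 \|SF\|_{1,w}+\|S_0F\|_{2,w}\le C\|F\|_w,\label{eq:energy}\\
 |S^lF(y)|+\textstyle\sum_{j\le2}|\nabla^jS_0^lF(y)|\le C_l\|F\|_{(y)}\qquad(l\ge d+2),\label{eq:smooth}\\
 \|\nabla SF\|_{L^2(U(y,Ck))}\le Ck^\alpha\|F\|_{(y)}.\label{eq:hole}
\end{gather}
We fix $J=2d+4$.

The next proposition is all that we take from stochastic homogenization. Underlined norms are normalized by volume.

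\begin{proposition}\label{prop:AKM}
\textup{(i)} There are functions $\phi_j=y_j+\chi_j$ on $\R^d$ and skew-symmetric matrix fields $\sigma_j$ with $A\nabla\phi_j=\mathbf e_j+\dv\sigma_j$. The gradients $\nabla\chi_j$ are stationary and centered, their local suprema have all moments, and
\[
 \sup_{|y|\le k^{-C}}\big(|\chi|+|\nabla\chi|+|\sigma|\big)\prec1 .
\]
\textup{(ii)} For $y\in\overline U$ there is a random variable $\mathcal X_y\ge1$, each of whose moments is bounded uniformly, with the following property. If $Lu=F$ in $U(y,r)$, $u=0$ on $\pa U\cap B(y,r)$, and $k\mathcal X_y\le r'\le r\le1$, then
\[
 \|\nabla u\|_{\underline L^2(U(y,r'))}\le C\big(\|\nabla u\|_{\underline L^2(U(y,r))}+r\|F\|_{L^\infty(U(y,r))}\big).
\]
\end{proposition}

Part (i) follows from \cite[Theorem~4.1 and \S6.1]{AKM} and local Schauder estimates. For $F=0$, part (ii) follows from the interior and boundary estimates \cite[Theorems~3.3 and~3.18]{AKM}. For general $F$, one compares $u$ with its $L$-harmonic replacements on dyadic scales and sums the errors. Combining (ii) with Schauder estimates at scale $k$, we obtain, for all $y$ and all $Ck\le r\le1$,
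\begin{equation}\label{eq:lip}
 |\nabla u(y)|\prec\|\nabla u\|_{\underline L^2(U(y,r))}+r\|F\|_{L^\infty(U(y,r))}.
\end{equation}
In particular, by \eqref{eq:energy} and \eqref{eq:smooth},
\begin{equation}\label{eq:gradS}
 |\nabla S^JF(y)|\prec\|F\|_{(y)} .
\end{equation}

We next record homogenization across one wavelength. We use the convention $\nabla\phi\,\xi=\sum_j\xi_j(\nabla\phi_j)(x/k)$.

\begin{lemma}\label{lem:hom}
On an overwhelming event, for all weights $w$ and all $F$ and $g$, the functions $u=SF$ and $u_0=S_0F$ satisfy
\begin{gather}
 \|u-u_0\|_w+\|\one_{\rho\ge1}(\nabla u-\nabla\phi\,\nabla u_0)\|_w\le Ck^{1/3}\|F\|_w,\label{eq:hom}\\
 \Big|\int_U(A\nabla u-\nabla u_0)\cdot g\Big|\le Ck^{1/3}\|F\|_w\|g\|_{1,1/w}.\label{eq:flux}
\end{gather}
\end{lemma}

\begin{proof}
Let $\tau=k^{2/3}$, $\chi^k=k\chi(\cdot/k)$, and $\sigma^k=k\sigma(\cdot/k)$. On an overwhelming event, $|\chi^k|+|\sigma^k|\le\tau$ in $U$. Let $\zeta$ vanish for $\rho\le\tau$ and equal $1$ for $\rho\ge2\tau$, with $|\nabla\zeta|\le C/\tau$. Then $v=u-u_0-\zeta\chi_j^k\pa_ju_0$ belongs to $H^1_0(U)$, and
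\begin{gather*}
 A\nabla u-\nabla u_0=A\nabla v+\dv(\zeta\sigma_j^k\pa_ju_0)+\mathsf r,\\
 \mathsf r=(1-\zeta)(A-I)\nabla u_0+(\chi_j^kA-\sigma_j^k)\nabla(\zeta\pa_ju_0).
\end{gather*}
Since $\int_{\rho\le2\tau}w|\nabla u_0|^2\le C\tau\|u_0\|_{2,w}^2$, we have $\|\mathsf r\|_w\le C\tau^{1/2}\|F\|_w$. The field $\dv(\zeta\sigma_j^k\pa_ju_0)$ is divergence free, and $\dv(A\nabla u-\nabla u_0)=u-u_0$. Hence $(L+1)v=\dv\mathsf r-\zeta\chi_j^k\pa_ju_0$. The weighted energy estimate gives $\|v\|_{1,w}\le C\tau^{1/2}\|F\|_w$, which implies \eqref{eq:hom}. Integrating the term with $\sigma^k$ by parts gives \eqref{eq:flux}.
\end{proof}

The small loss in \eqref{eq:gradS} disappears after integration over the boundary.

\begin{lemma}\label{lem:trace}
On an overwhelming event, $\int_{\pa U}|\nabla S^JF|^2\le C\int_Ue^{-c\rho}|F|^2$ for all $F$.
\end{lemma}

\begin{proof}
Let $r=k^{1/2}$. For $y\in\pa U$, let $Y_y$ be the best constant in \eqref{eq:lip} at radius $r$. Then $Y_y\le C\mathcal X_y^{d/2}$, and $Y_y$ depends only on $A$ in $U(y,r)$. Cut a unit patch of $\pa U$ into pieces of diameter $r$. The integrals of $Y^2$ over the pieces fall into boundedly many independent families. By the Marcinkiewicz--Zygmund inequality, their sum fluctuates by $O(r^{(d-1)/2})$ in every $L^p$. Thus, on an overwhelming event, the integral of $Y^2$ over each unit patch is at most $C$. We may also assume that $k\mathcal X_y\le r$ on a $k$-net of $\pa U$. Proposition~\ref{prop:AKM}(ii) then gives $|\nabla S^JF(y)|\le CY_y\|F\|_{(y)}$. Square and integrate in $y$.
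\end{proof}

Finally, we state the concentration inequality. The superscript $(z)$ means that $\omega_z$ has been replaced by an independent copy, and $\|\cdot\|_p$ is the Schatten norm.

\begin{lemma}\label{lem:ES}
Let $Y$ be a random operator on $L^2(U)$ that depends on at most $k^{-C}$ of the $\omega_z$ and satisfies $\|Y\|_{2d}\le k^{-C}$. Put $Y_z=Y-Y^{(z)}$, and let $\lambda\ge k^C$ be deterministic. If $\|\sum_zY_z^*Y_z\|+\|\sum_zY_zY_z^*\|\prec\lambda^2$, then $\|Y-\E Y\|\prec\lambda$.
\end{lemma}

\begin{proof}
For a Hermitian matrix $X$ depending on independent variables, Paulin, Mackey, and Tropp \cite[Theorem~4.2]{PMT} proved that, for integers $p\ge1$,
\[
 \E\|X-\E X\|_{2p}^{2p}\le(4p-2)^p\,\E\|V\|_p^p,\qquad V=\tfrac12\sum_z\E\big[(X-X^{(z)})^2\,\big|\,\omega\big].
\]
The constant does not depend on the dimension. By finite-rank compression, the inequality applies to $X=\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$. Since $\|V\|_p^p\le\|V\|^{p-d}\|V\|_d^d\le k^{-C}\|V\|^{p-d}$, with $C$ independent of $p$, the claim follows from Markov's inequality with $p$ large.
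\end{proof}

\section{A Rellich identity in a random medium}\label{sec:rellich}

Fix $\delta\in(0,1)$, put $\gamma=\frac13\min\{\alpha,\delta/2,1/3\}$, and assume that
\begin{equation}\label{eq:range}
 \max\{R^{-1},k^{d-\delta}\}\le\eta\le1 .
\end{equation}
Let $G_\eta=(L-1-i\eta)^{-1}$. For $e\in k\mathcal Z$, let $L^e$ and $G_\eta^e$ be the operators on the \emph{same} domain $U$ with coefficients $A((x+e)/k)$. They have the same law as $L$ and $G_\eta$. Let $\mathcal W$ consist of $w_\pa$ and the weights $w_\pa+w_y$, $y\in\overline U$. Up to bounded factors, it has only $k^{-C}$ elements. For $w\in\mathcal W$ we write $m=w+\eta$.

Let $\mathbf F(\eta)$ be the event that, for all $e\in k\mathcal Z$ with $|e|\le1/k$, the estimates of Lemma~\ref{lem:hom} hold for $L^e$, and
\begin{equation}\label{eq:F}
 \|m^{1/2}(G_\eta^e-G_\eta)\|\le k^\gamma\eta^{-1/2}\qquad(w\in\mathcal W).
\end{equation}
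We first derive deterministic consequences of $\mathbf F(\eta)$, and then prove that this event is overwhelming.

For $u\in H^2\cap H^1_0(U)$, set
\begin{gather*}
 f=(L-1)u,\qquad u_0=S_0(L+1)u,\qquad q=(-\Delta-1)u_0=f+2(u-u_0),\\
 \cN^2=\eta\|u\|^2+\eta^{-1}\|f\|^2,\qquad \cK=\|u\|_w+\cN .
\end{gather*}
On $\mathbf F(\eta)$,
\begin{equation}\label{eq:K}
 \|u\|_{1,m}+\|u_0\|_{2,m}\le C\cK,\qquad\|u-u_0\|_m\le Ck^{1/3}\cK .
\end{equation}
With $\tau_eu=u(\cdot-e)$, define
\[
 W(b,e)=\int\nabla b\cdot\big(\tau_e\bar u_0\,\nabla u_0-u_0\nabla\tau_e\bar u_0\big).
\]
The following lemma expresses the approximate conservation of momentum.

\begin{lemma}\label{lem:green}
Assume $\mathbf F(\eta)$. Let $e\in k\mathcal Z$ with $|e|\le\ell$, where $\ell$ is fixed. Let $b$ be supported in $U$ at distance more than $|e|$ from $\pa U$, with $|b|\le C$ and $|\nabla b|+|\nabla^2b|\le Cm$. Then
\[
 W(b,e)=\int b\,\big(f\,\tau_e\bar u-u\,\tau_e\bar f\big)+O_\ell(k^\gamma\cK^2).
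\]
\end{lemma}

\begin{proof}
Since $u=G_\eta(f-i\eta u)$, the function $v=G_\eta^e(f-i\eta u)$ satisfies
\[
 \|v-u\|_m\le2k^\gamma\cN,\qquad(L^e-1)v=f':=f+i\eta(v-u).
\]
Thus $(L-1)\tau_ev=\tau_ef'$ near the support of $b$, and Green's identity gives
\[
 \int\nabla b\cdot\big(\tau_e\bar v\,A\nabla u-u\,A\nabla\tau_e\bar v\big)=\int b\,\big(f\,\tau_e\bar v-u\,\tau_e\bar f'\big).
\]
On the right, replacing $(v,f')$ by $(u,f)$ costs at most $C(\|f\|+\eta\|u\|)\|v-u\|\le Ck^\gamma\cN^2$.

On the left, let $v_0=S_0(L^e+1)v$. Then $v_0-u_0=(2+i\eta)S_0(v-u)$, so $\|v_0-u_0\|_{2,m}\le Ck^\gamma\cN$. Moreover, \eqref{eq:K} holds for $v$ and $v_0$. The fields $\tau_e\bar v\,\nabla b$ and $\tau_{-e}(u\nabla b)$ have $\|\cdot\|_{1,1/m}$ norm at most $C\cK$. By \eqref{eq:flux} for $L$ and for $L^e$, we may replace the two fluxes by $\nabla u_0$ and $\nabla\tau_e\bar v_0$. We then replace $u$, $v$, and $v_0$ by $u_0$. Each replacement costs $O(k^\gamma\cK^2)$.
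\end{proof}

For a real vector field $h$, consider the Rellich form
\[
 Q(h)=\int_U\Big(2\pa_ih_j\re(\pa_iu_0\,\pa_j\bar u_0)+\Delta h\cdot\re(u_0\nabla\bar u_0)\Big)-\int_{\pa U}(h\cdot n)|\nabla u_0|^2 .
\]
The classical identity reads
\begin{equation}\label{eq:classical}
 Q(h)=\re\int_Uq\,\big(2h\cdot\nabla\bar u_0+\bar u_0\dv h\big).
\end{equation}
It is of no use in the bulk, since we only know that $q-f$ has relative size $k^{1/3}$, which may be much larger than $\eta$. The next proposition removes this error.

\begin{proposition}\label{prop:rellich}
Assume $\mathbf F(\eta)$. If $|h|\le C$ and $|\nabla h|+|\nabla^2h|\le Cm$, then
\[
 |Q(h)|\le C\cN^2+Ck^{\gamma/2}\cK^2 .
\]
\end{proposition}

\begin{proof}
Note that $\|f\|(\|u\|_{H^1}+\|u_0\|_{H^1})\le C\cN^2$, and that $m\ge c$ where $\rho\le2$. Using a cutoff, we may suppose that $h$ is supported either in $\{\rho\le2\}$ or in $\{\rho\ge1\}$. In the first case, the claim follows from \eqref{eq:classical} and \eqref{eq:K}.

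In the second case, let $b=h_j$ and let $|e|$ be small. We have $\re W(b,0)=0$. Differentiate $W(b,te)$ in $t$, and move the translation onto the factors $\nabla b\cdot\nabla u_0$ and $u_0\nabla b$, whose $\|\cdot\|_{1,1/m}$ norms are $O(\cK)$. This gives
\[
 \re W(b,e)=-\re\int\nabla b\cdot\big(\pa_e\bar u_0\,\nabla u_0-u_0\nabla\pa_e\bar u_0\big)+O(|e|^2\cK^2),\qquad\pa_e=e\cdot\nabla .
\]
The integral in Lemma~\ref{lem:green} has real part
\[
 \re\int\bar f\,\big(b\,\tau_eu-\tau_{-e}(bu)\big)=O\big(|e|\,\|f\|\,\|u\|_{H^1}\big)=O(|e|\cN^2).
\]
Take $\theta=k^{\gamma/2}$ and $e\in k\mathcal Z$ with $|e-\theta\mathbf e_j|\le Ck$. Dividing by $\theta$ and summing in $j$, we obtain
\[
 \Big|\re\int\pa_ih_j\big(\pa_iu_0\,\pa_j\bar u_0-u_0\,\pa_i\pa_j\bar u_0\big)\Big|\le C\cN^2+Ck^{\gamma/2}\cK^2 .
\]
One integration by parts shows that the left side is $|Q(h)|$.
\end{proof}

Two choices of $h$ now exclude concentration near the boundary and near a point.

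\begin{proposition}\label{prop:apriori}
Assume $\mathbf F(\eta)$. Then
\[
 \|u\|_{w_*}\le C\cN,\qquad\|u\|_w\le C_\beta k^{-\beta}\cN\quad(w\in\mathcal W,\ \beta>0).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the boundary layer.} Take $w=w_\pa$ and $h=\Psi(\rho)\nabla\rho$, where
\[
 \Psi(t)=\int_0^t\psi^2,\qquad\psi(t)=e^{-\sqrt{1+t}},\qquad p(t)=-\psi'/\psi=\tfrac12(1+t)^{-1/2}.
\]
Then $h=0$ on $\pa U$. Write $\pa_\rho=\nabla\rho\cdot\nabla$ and $v=\psi(\rho)u_0$. Higher derivatives of $\rho$ are $O(1/R)$, and $\psi(\rho)^2=O(1/R)$ wherever $|\nabla\rho|\ne1$. Hence, up to errors $O(R^{-1}\|u_0\|_{H^1}^2)=O(\cN^2)$,
\[
 Q(h)=\int2\psi^2|\pa_\rho u_0|^2+2\psi\psi'\re(u_0\pa_\rho\bar u_0)=\int2|\pa_\rho v|^2+p\,\pa_\rho|v|^2=\int2|\pa_\rho v|^2-p'|v|^2 .
\]
Since $-p'=\frac14(1+t)^{-3/2}$, Proposition~\ref{prop:rellich} and \eqref{eq:K} give
\[
 \|u\|_{w_*}^2\le C\cN^2+Ck^{\gamma/2}\cK^2 .
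\]
We have $w_\pa\le C|\log k|^3w_*+k^{2d}$ and $k^{2d}\le\eta$. Therefore the last term can be absorbed, and $\cK^2\le C|\log k|^3\cN^2$. This proves the first estimate, and the second for $w=w_\pa$. By the trace theorem, also $\int_{\pa U}|\nabla u_0|^2\le C\|u_0\|_{2,w_*}^2\le C\cN^2$.

\emph{Step 2: a point.} Take $w=w_\pa+w_y$ and the Morawetz field
\[
 h=R^{-\beta}\nabla r^{1+\beta},\qquad r=(\Lambda^2+|x-y|^2)^{1/2},
\]
with $0<\beta<1$ and $\Lambda=\Lambda(\beta)$ large. For $\varpi=r^{\beta-1}$ we have $R^\beta\nabla h\ge\beta\varpi I$ and $R^\beta|\Delta h|\le C\Lambda^{-1}\varpi$. Put $\mathcal B=R^\beta(\cN^2+k^{\gamma/2}\cK^2)$. Proposition~\ref{prop:rellich} and Step~1 give
\[
 2\beta\|\nabla u_0\|_\varpi^2-C\Lambda^{-1}\|u_0\|_\varpi\|\nabla u_0\|_\varpi\le C_\beta\mathcal B .
\]
Testing $(-\Delta-1)u_0=q$ with $\varpi\bar u_0$ gives
\[
 \|u_0\|_\varpi^2\le C\|\nabla u_0\|_\varpi^2+C\|q\|_\varpi^2\le C\|\nabla u_0\|_\varpi^2+C_\beta\mathcal B .
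\]
For large $\Lambda$ it follows that $\|u\|_{w_y}^2\le C_\beta\mathcal B$. Since $R\le k^{-2d}$, the term $R^\beta k^{\gamma/2}\cK^2$ is absorbed when $\beta$ is small. Renaming $\beta$ completes the proof.
\end{proof}

We can now close the argument by induction on the spectral resolution.

\begin{theorem}\label{thm:F}
In the range \eqref{eq:range}, the event $\mathbf F(\eta)$ is overwhelming, and
\begin{equation}\label{eq:lap}
 \sup_{w\in\mathcal W}\|w^{1/2}G_\eta\|\prec\eta^{-1/2}.
\end{equation}
\end{theorem}

\begin{proof}
If $\mathbf F(\eta)$ is overwhelming, then \eqref{eq:lap} follows from Proposition~\ref{prop:apriori}, because $u=G_\eta g$ has $\cN\le C\eta^{-1/2}\|g\|$. Also, \eqref{eq:lap} is trivial for $\eta=1$. It therefore suffices to prove the following: if \eqref{eq:lap} holds on $[\eta_1,1]$, and $\eta\ge k^\gamma\eta_1$ satisfies \eqref{eq:range}, then $\mathbf F(\eta)$ is overwhelming. Boundedly many such steps cover the whole range.

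\emph{Step 1: a priori bounds.} By the spectral theorem, $\eta\|w^{1/2}G_\eta\|$ is nondecreasing in $\eta$. Hence, with $H=k^{-\gamma/2}$,
\[
 \|m^{1/2}G_{\eta'}\|\prec H\eta'^{-1/2}\qquad(\eta\le\eta'\le1).
\]
The same bound holds for $G_{\eta'}^*$, which is the complex conjugate of $G_{\eta'}$. Write $G=G_\eta$. Summing the identity $G_{\eta'}-G_{2\eta'}=-i\eta'G_{\eta'}G_{2\eta'}$ over dyadic $\eta'$ gives
\begin{equation}\label{eq:twosided}
 \|w_y^{1/2}Gm^{1/2}\|\prec H^2 .
\end{equation}
Changing $\omega_z$ changes the coefficients only in $Q_z=U(kz,Ck)$. These sets have bounded overlap. Let $\one_z$ be the indicator of $Q_z$. With $\mathsf c=2+i\eta$ we have
\begin{equation}\label{eq:iterate}
 G=\sum_{l=1}^J\mathsf c^{\,l-1}S^l+\mathsf c^{\,J}S^JG .
\end{equation}
By \eqref{eq:hole} and \eqref{eq:gradS}, $\|\one_z\nabla Gg\|\prec k^\alpha\|g\|_{(kz)}+k^{d/2}\|Gg\|_{(kz)}$. Consequently,
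\begin{equation}\label{eq:site}
 \|\one_z\nabla G\|\prec k^\alpha+k^{d/2}H\eta^{-1/2},\qquad\|\one_z\nabla Gm^{1/2}\|\prec k^\alpha m(kz)^{1/2}+k^{d/2}H^2 .
\end{equation}
From $G=S+\mathsf cSG$ and \eqref{eq:energy}, we also have
\begin{equation}\label{eq:global}
 \|\nabla G\|\le C\eta^{-1},\qquad\|m^{1/2}\nabla G\|+\|\nabla G^*m^{1/2}\|\prec H\eta^{-1/2}.
\end{equation}
These bounds hold simultaneously for all the resolvents $G^{(z)}$, which have the same law as $G$.

\emph{Step 2: the variance.} Let $Y=m^{1/2}G$. By the min-max principle, $\|Y\|_{2d}\le k^{-C}$. The resolvent identity gives
\[
 G-G^{(z)}=G^{(z)}\nabla^*(A^{(z)}-A)\nabla G=G\nabla^*(A^{(z)}-A)\nabla G^{(z)} .
\]
Let $\|g\|=1$. The first expression, \eqref{eq:site}, and \eqref{eq:global} yield
\begin{align*}
 \sum_z\|Y_zg\|^2&\le C\sum_z\|\one_z\nabla G^{(z)*}m^{1/2}\|^2\,\|\one_z\nabla Gg\|^2\\
 &\prec k^{2\alpha}\|\nabla Gg\|_m^2+k^dH^4\|\nabla Gg\|^2\prec\lambda^2,
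\end{align*}
where $\lambda=\eta^{-1/2}H^2\big(k^\alpha+(k^d/\eta)^{1/2}\big)$. The second expression yields
\[
 \sum_z\|Y_z^*g\|^2\le C\sup_z\|\one_z\nabla G^{(z)}\|^2\,\|\nabla G^*m^{1/2}g\|^2\prec\lambda^2 .
\]
By Lemma~\ref{lem:ES}, $\|m^{1/2}(G-\E G)\|\prec\lambda\le2k^{2\gamma}\eta^{-1/2}$. The same is true of each $G^e_\eta$, and $\E G^e_\eta=\E G$. This proves \eqref{eq:F}.
\end{proof}

\section{From packets to wave observability}\label{sec:obs}

We use the following Euclidean, time-independent case of the main theorem of \cite{BDL}. For $x\in\pa\Om$ and a tangent vector $\xi'$ with $|\xi'|\le1$, put $\nu=(1-|\xi'|^2)^{1/2}$ and $\xi^\pm=\xi'\mp\nu n$.

\begin{supportbox}
Let $\mathfrak m$ be a nonnegative measure on $\R^d\times\R^d$ supported in $\overline\Om\times\{|\xi|=1\}$, and let $\mathfrak n$ be a nonnegative measure on $\{|\xi'|\le1\}\subset T^*\pa\Om$. Suppose that, for all test functions $a$,
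\begin{equation}\label{eq:transport}
 \int2\xi\cdot\nabla_xa\,d\mathfrak m=-\int\frac{a(x,\xi^+)-a(x,\xi^-)}{2\nu}\,d\mathfrak n,
\end{equation}
where the quotient is extended continuously to $\nu=0$. Then the support of $\mathfrak m$ is a union of complete generalized rays.
\end{supportbox}

The packet estimate is as follows.

\begin{theorem}\label{thm:packet}
Assume \textup{(GCC)}. There are $\varkappa,c,C>0$ such that the following holds for $1\le R\le k^{-d+\delta}$, on an overwhelming event. Every $u$ in the range of $\one_{[1-\varkappa/R,1+\varkappa/R]}(\sqrt L)$ satisfies
\[
 \frac cR\|u\|^2\le\int_{R\Gamma}|\nabla u|^2+\frac1R\int_{R\cO}|u|^2\le\frac CR\|u\|^2 .
\]
\end{theorem}

\begin{proof}
Take $\eta=1/R$ and $w=w_\pa$, and work on the intersection of $\mathbf F(\eta)$ with the event of Lemma~\ref{lem:trace}. Let $\varkappa\le1$. The function $F=(L+1)^Ju$ lies in the same packet as $u$. Lemma~\ref{lem:trace} and Proposition~\ref{prop:apriori}, applied to $F$, give
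\[
 \int_{\pa U}|\nabla u|^2\le C\|F\|_{w_*}^2\le C\|u\|^2/R .
\]
This proves the upper bound.

Suppose that the lower bound fails for every choice of $\varkappa$, $c$, and the upper threshold for $k$. Then there is a sequence of parameters with $k\to0$, of realizations in the above event, and of functions $u$, such that
\[
 \|u\|^2=R,\qquad R\|f\|^2\to0,\qquad\int_{R\Gamma}|\nabla u|^2+\frac1R\int_{R\cO}|u|^2\to0 .
\]
We omit the index and pass to subsequences freely. We have $\cN\to1$, so Proposition~\ref{prop:apriori} gives
\begin{equation}\label{eq:seq}
 \|u_0\|_{2,w_*}\le C,\qquad k^\gamma\cK^2\to0,\qquad\|q\|_{w_*}\to0,\qquad\|u-u_0\|=o(\|u\|).
\end{equation}

\emph{Step 1: the boundary flux.} The function $g=-\pa_nu_0$ is bounded in $H^{1/2}(\pa U)$. For $\Phi\in H^2(U)$ supported in $\{\rho\le1\}$,
\[
 \int_{\pa U}(n\cdot A\nabla u+g)\Phi=\int_U(A\nabla u-\nabla u_0)\cdot\nabla\Phi+(u-u_0)\Phi .
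\]
By Lemma~\ref{lem:hom}, $n\cdot A\nabla u+g\to0$ in $H^{-3/2}(\pa U)$. Let $\vartheta\in C_c^\infty(\Gamma)$. Then $\vartheta(\cdot/R)g$ tends to $0$ in $H^{-3/2}$, and hence in $L^2$ by interpolation. The constants in these trace and interpolation inequalities are uniform for $R\ge1$.

If $R$ stays bounded, then $u_0(R\,\cdot)$ converges to a nonzero Dirichlet eigenfunction of $\Delta$ in $\Om$. It vanishes on $\cO$, and its normal derivative vanishes on $\Gamma$. This contradicts Holmgren's theorem. We may therefore assume that $R\to\infty$.

Extend $u_0$ and $q$ by zero, so that
\begin{equation}\label{eq:jump}
 (-\Delta-1)u_0=q-g\,d\sigma\qquad\text{in }\R^d .
\end{equation}
Let $\mathfrak m$ and $\mathfrak n$ be semiclassical measures, at scale $1/R$, of $R^{(d-1)/2}u_0(R\,\cdot)$ on $\R^d$ and of $R^{(d-1)/2}g(R\,\cdot)$ on $\pa\Om$; see \cite{Zw}. We have $\|u_0\|_{H^1}\le C\|u\|$, and the right side of \eqref{eq:jump} is $o(\|u\|)$ in $H^{-1}$. Hence $\mathfrak m$ is a probability measure on $\overline\Om\times\{|\xi|=1\}$. It vanishes over $\cO$, and $\mathfrak n$ vanishes over $\Gamma$.

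\emph{Step 2: the profile near the boundary.} Put $v(t)(x)=u_0(x-tn(x))$ for $x\in\pa U$, and $\Lambda=-\Delta_{\pa U}$. By \eqref{eq:seq}, for each fixed $t_0$,
\[
 v''+(1-\Lambda)v\to0\quad\text{in }L^2((0,t_0)\times\pa U),\qquad v(0)=0,\qquad v'(0)=g .
\]
Let $\Pi$ be the spectral projection of $\Lambda$ onto a fixed bounded interval. Duhamel's formula gives
\begin{equation}\label{eq:profile}
 \Pi v(t)=\frac{\sin(t\sqrt{1-\Lambda})}{\sqrt{1-\Lambda}}\,\Pi g+o(1).
\end{equation}
If the interval lies in $[1+s^2,\infty)$ with $s>0$, then \eqref{eq:seq} implies
\[
 \limsup\|\Pi g\|_{L^2(\pa U)}^2\int_0^{t_0}(1+t)^{-3/2}e^{-2\sqrt{1+t}}\,\frac{\sinh^2(st)}{s^2}\,dt\le C,
\]
with $C$ independent of $t_0$. Letting $t_0\to\infty$, we find that $\Pi g\to0$. The components of $g$ and $v$ at large tangential frequencies are uniformly small, by their Sobolev bounds. Thus $\mathfrak n$ is supported in $\{|\xi'|\le1\}$. Moreover, \eqref{eq:profile} holds in $L^2((0,t_0)\times\pa U)$ with $v(t)$ on the left, and on the right with $\Pi$ replaced by a smooth cutoff of $\Lambda$ equal to $1$ near $[0,1]$.

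\emph{Step 3: removal of the bulk error.} For $b\in C_c^\infty(\R^d\times\R^d)$, set
\[
 \mathsf Bv(x)=\int b(x/R,e)\,v(x+e)\,de,\qquad a(x,\xi)=\int b(x,e)e^{ie\cdot\xi}\,de .
\]
Thus $\mathsf B$ is the semiclassical operator with symbol $a$. We claim that
\begin{equation}\label{eq:bulk}
 \langle\mathsf Bu_0,q\rangle-\langle\mathsf Bq,u_0\rangle\to0 .
\end{equation}
Let $b$ vanish for $|e|\ge\ell$. Let $\zeta(x)$ be a cutoff that equals $1$ where $\rho\ge\ell+3$, and vanishes where $\rho\le\ell+2$ and outside $U$. The contribution of $(1-\zeta)b$ to \eqref{eq:bulk} is $O(\|q\|_{w_*}\|u_0\|_{w_*})=o(1)$. By Green's identity, the contribution of $\zeta b$ is the complex conjugate of
\[
 \int W\big(\zeta\,\bar b(\cdot/R,e),-e\big)\,de .
\]
The function $W$ is Lipschitz in its second argument with constant $C\cK^2$. We may therefore move this argument to $k\mathcal Z$ at a cost $O(k\cK^2)$. Lemma~\ref{lem:green} then bounds the integrand by $C\|f\|\|u\|+Ck^\gamma\cK^2=o(1)$.

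\emph{Step 4: the transport equation.} By \eqref{eq:jump} and \eqref{eq:bulk},
\[
 \langle[-\Delta,\mathsf B]u_0,u_0\rangle=-\int_{\pa U}\mathsf Bu_0\,\bar g+\int_{\pa U}g\,\overline{\mathsf B^*u_0}+o(1).
\]
The left side tends to $-2i\int\xi\cdot\nabla_xa\,d\mathfrak m$. On sets of bounded diameter, boundary normal coordinates are Euclidean up to $O(1/R)$. Hence the trace of $\mathsf Bu_0$ is $\int_0^\ell\mathsf B_tv(t)\,dt+o(1)$, where $\mathsf B_t$ is a semiclassical operator on $\pa\Om$ with symbol
\[
 b_t(x,\xi')=\int_{e'\perp n}b(x,e'-tn)e^{ie'\cdot\xi'}\,de' .
\]
By Step~2, the first boundary term tends to $-\int\!\int_0^\infty b_t\,\nu^{-1}\sin(t\nu)\,dt\,d\mathfrak n$. In the same way, the second gives the corresponding integral over $t<0$. Their sum is
\[
 -\int\frac{a(x,\xi^+)-a(x,\xi^-)}{2i\nu}\,d\mathfrak n .
\]
This proves \eqref{eq:transport} for our symbols $a$. They are dense in $C^2_{\mathrm{loc}}$, and both measures have compact support, so \eqref{eq:transport} holds in general.

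By the support theorem, the support of $\mathfrak m$ contains a complete generalized ray. This ray avoids $\cO$. Near a point of $\Gamma$, equation \eqref{eq:transport} reduces to $\xi\cdot\nabla_x\mathfrak m=0$. There the support of $\mathfrak m$ is a union of straight segments contained in $\overline\Om$, so it contains no escape point over $\Gamma$. This contradicts (GCC).
\end{proof}

To pass to waves, we use the criterion of \cite[Corollary~2.17]{Miller}, in the two-sided form proved in \cite[Section~4]{GWW} and \cite[Section~2]{HZ}.

\begin{packetbox}
Let $D$ be self-adjoint on a finite-dimensional Hilbert space, and let $\mathcal C$ be a linear map into a Hilbert space. Suppose that $c_1\|v\|^2\le\|\mathcal Cv\|^2\le C_1\|v\|^2$ whenever the spectral support of $v$ lies in an interval of length $\varkappa$. Then there are $c,C,T_0>0$, depending only on $c_1,C_1,\varkappa$, such that for all $v$ and $T\ge T_0$,
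\[
 c\|v\|^2\le\frac1T\int_0^T\|\mathcal Ce^{itD}v\|^2\,dt\le C\|v\|^2 .
\]
\end{packetbox}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\delta<1$ and that $\eps$ is small. Let $N$ be the largest admissible cutoff. For $1\le\mu\le\sqrt N+1$, put $R=\mu$ and $k=\eps\mu$. Then
\[
 \eps\le k\le C\eps^{1/(d+1)},\qquad k^dR=\eps^d\mu^{d+1}\le C\eps^{(d+1)\delta/2}\le k^\delta .
\]
Apply Theorem~\ref{thm:packet} to every $\mu$ in a $\varkappa/4$-net of this interval, and let $\Sigma=\sqrt{\cL_\eps}$. With probability $1-O(\eps^p)$ for every $p$, all $v\in\cA_{\eps,N}$ whose $\Sigma$-spectrum lies in an interval of length $\varkappa$ satisfy
\[
 c\|v\|^2\le\|\nabla\Sigma^{-1}v\|_{L^2(\Gamma)}^2+\|v\|_{L^2(\cO)}^2\le C\|v\|^2 .
\]
Here we rescaled the estimate for $u=\Sigma^{-1}v$, and decreased $\varkappa$ to absorb $\|v-\mu u\|\le\varkappa\|u\|$.

Write $u_\eps=\Sigma^{-1}(e^{it\Sigma}v_++e^{-it\Sigma}v_-)$, so that $\mathcal E_\eps=2\|v_+\|^2+2\|v_-\|^2$. Take
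\[
 D=\Sigma\oplus(-\Sigma),\qquad\mathcal C(v_+,v_-)=\big(\nabla\Sigma^{-1}(v_++v_-)|_\Gamma,\ i(v_+-v_-)|_\cO\big).
\]
Since $\Sigma\ge2$, an interval of length $\varkappa$ meets only one branch of the spectrum of $D$. The packet criterion now gives \eqref{eq:obs}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:control}]
On $\pa\Om$, the conormal derivative $\pa_{\nu_\eps}u=n\cdot A\nabla u$ of a Dirichlet solution is comparable in modulus to $|\nabla u|$. By \eqref{eq:obs}, the form $\int_0^T\!\int_\Gamma\pa_{\nu_\eps}u\,\pa_{\nu_\eps}\bar v$ is thus comparable to $T$ times the energy on the solutions of \eqref{eq:wave}. Let $u$ represent the functional $v\mapsto\langle\theta_1,v(0)\rangle-\langle\theta_0,\pa_tv(0)\rangle$ in this form, and take $g_\eps=\one_\Gamma\pa_{\nu_\eps}u$. The norm bound follows from coercivity. Green's identity shows that the projected final state vanishes, as in \cite{Lions} and \cite[Section~4]{GWW}.
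\end{proof}

\section{Failure above the Rayleigh scale}\label{sec:sharp}

Let $A$ be given by \eqref{eq:bern}. By cubic symmetry $\widehat A$ is scalar. We divide $A$, and hence $\varphi$, by this scalar, so that $\widehat A=I$ and $\mathcal Z=\Z^d$. Fix a small $s>0$ and set
\[
 K=k^{-s},\qquad\eta=k^d/K,\qquad U=B(0,R),\qquad R=k^{-1/2}/\eta .
\]
We write $X\la Y$ if $X\prec K^CY$ with $C$ independent of $s$. Thus $k^d/\eta\la1$. A point $y$ is in the \emph{bulk} if $\rho(y)\ge k^{-1/4}/\eta$, and a site $z$ is in the bulk if $kz$ is. The remaining points and sites form a fraction $O(k^{1/4})$ of the total.

For $E\in[1,2]$, let
\[
 G=(L-E-i\eta)^{-1},\qquad\Theta=((1+E)S_0)^J,\qquad X=\Theta G\Theta,\qquad V_j=\Theta\pa_j\Theta .
\]
The operator $X$ has a symmetric kernel, and $V_j$ is real, bounded, and skew-adjoint. After a dilation, Theorem~\ref{thm:F} applies at energy $E$ and resolution $k^{d-s}$. Step~1 of its proof, with $H=K$, gives
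\begin{equation}\label{eq:beyond}
 \|w_y^{1/2}G\|\la\eta^{-1/2},\qquad\|w_y^{1/2}Gw_{y'}^{1/2}\|\la1 .
\end{equation}
The identity \eqref{eq:iterate} holds with $\mathsf c=1+E+i\eta$. Since $|S^l\Theta g(y)|\le C_l\|g\|_{(y)}$ for $l\ge0$, the estimate \eqref{eq:lip} gives
\begin{equation}\label{eq:gradG}
 |\nabla G\Theta g(y)|\prec\|G\Theta g\|_{(y)}+\|g\|_{(y)}\la\eta^{-1/2}\|g\| .
\end{equation}
We also use the Combes--Thomas estimate: $G$ and $\nabla G$ decay exponentially away from the diagonal, in $L^2$, at the length scale $1/\eta$.

Let $\psi_{y,j}\in L^2(U)$ be the real function with $\int\psi_{y,j}\,g=\pa_j\Theta g(y)$. For a site $z$, put $a_j=X\psi_{kz,j}$. By \eqref{eq:smooth} and \eqref{eq:beyond}, $\|a_j\|\la\eta^{-1/2}$. Superscripts $0$ and $1$ indicate the value assigned to $\omega_z$. Fixing this value at most doubles the probability of an exceptional event. Let $\D_zX=X^1-X^0$, write $(a\otimes b)g=a\int bg$, and put $\varsigma=1/(12d)$.

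The first lemma says that each site scatters like a dipole.

\begin{lemma}\label{lem:dipole}
For all $z$ we have $\|\D_zX\|_1\la1$. For $z$ in the bulk,
\[
 \Big\|\D_zX+k^d\sum_{i,j}P_{ij}\,a_i\otimes a_j\Big\|_1\la k^\varsigma,\qquad P_{ij}=\int_{\R^d}\varphi(y-z)\nabla\phi_i^1\cdot\nabla\phi_j^0\,dy .
\]
The law of $P$ does not depend on $z$ or $k$, all its moments are finite, and $P_{ii}>0$ almost surely.
\end{lemma}

\begin{proof}
The resolvent identity reads
\begin{equation}\label{eq:res}
 \int g'\,\D_zXg=-\int_{Q_z}\varphi(x/k-z)\,\nabla G^1\Theta g'\cdot\nabla G^0\Theta g\,dx .
\end{equation}
For fixed $x$, the integrand is a bilinear form of rank at most $d$ and norm $\la\eta^{-1}$, by \eqref{eq:gradG}. This proves the first bound.

Let $y=kz$ be in the bulk, and put $\xi=\nabla S_0^{2J}F(y)$ and $v=S^{2J}F-k\,\xi\cdot\phi(\cdot/k)$. By \eqref{eq:smooth} and repeated use of \eqref{eq:hom}, for $r\le1$,
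\[
 \|\nabla v\|_{\underline L^2(B(y,r))}\prec(r^{-d/2}k^{1/3}+r)\|F\|_{(y)},\qquad\|Lv\|_{L^\infty(B(y,r))}\le C\|F\|_{(y)} .
\]
With $r=k^{1/(3d)}$, the estimate \eqref{eq:lip} gives $|\nabla v|\prec k^\varsigma\|F\|_{(y)}$ on $Q_z$. Apply this to $F=G\Theta g$, and use \eqref{eq:iterate} with $2J$ in place of $J$. Since $\pa_j\Theta^2F(y)=\int a_jg$, we obtain on $Q_z$
\[
 \Big|\nabla G\Theta g-\sum_j\nabla\phi_j(x/k)\int a_jg\Big|\la k^\varsigma\eta^{-1/2}\|g\| .
\]
This holds for both values of $\omega_z$, and $\|a_j^1-a_j^0\|\le C\|\D_zX\|\la1$. Substitution into \eqref{eq:res} gives the expansion.

It remains to prove positivity. We work in microscopic variables, with $\varphi_z=\varphi(\cdot-z)$. Let $v$ be the finite-energy solution of $-\dv(A^1\nabla v)=\dv(\varphi_z\nabla\phi_i^0)$. Then $\phi_i^0+v-\phi_i^1$ is $A^1$-harmonic and grows sublinearly. By the large-scale Lipschitz estimate \cite[Theorem~3.3]{AKM}, it is constant. Hence $-\dv(A^0\nabla v)=\dv(\varphi_z\nabla\phi_i^1)$. Testing with $v$ gives
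\[
 P_{ii}=\int\varphi_z|\nabla\phi_i^1|^2+\int A^0\nabla v\cdot\nabla v .
\]
The first term is positive, by unique continuation for Lipschitz coefficients.
\end{proof}

Above the Rayleigh scale, Lemma~\ref{lem:ES} no longer shows that $G$ concentrates. Some scalar quantities still do, thanks to the curvature of the sphere. Put $I(u)=\sum_z\|\one_z\nabla u\|^4$.

\begin{lemma}\label{lem:L4}
For $u=G\Theta g$ and $r=k^{-1/3}$,
\[
 I(u)\prec k^d\Big(k^{1/6}\|u\|^2\sup_y\|u\|_{w_y}^2+k^{-5/6}\|g\|^4+\|\one_{\rho\le Cr}u\|^4\Big).
\]
\end{lemma}

\begin{proof}
Let $\|v\|_\sharp^4=\int\|v\|_{L^2(B(y,1))}^4\,dy$. This norm is dominated by both the $L^2$ and the $L^4$ norm. By \eqref{eq:gradG}, $I(u)\prec k^d(\|u\|_\sharp^4+\|g\|^4)$.

For $\lambda\le1/2$, the Fourier projection onto $\{\,|\,|\xi|^2-E|\le\lambda\}$ maps $L^2$ to $L^6$ with norm $O(\lambda^{1/2})$. This follows from the Tomas--Stein theorem \cite{Stein}, because $2(d+1)/(d-1)\le6$. By interpolation, its norm from $L^2$ to $L^4$ is $O(\lambda^{3/8})$. Summing over dyadic $\lambda\ge1/r$, we get
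\[
 \|v\|_\sharp\le Cr^{-3/8}\|v\|+Cr^{5/8}\|(\Delta+E)v\|\qquad(v\in H^2(\R^d)).
\]
Let $\{\zeta_i\}$ be a partition of unity at scale $r$ with centers $y_i$, and let $m_i=e^{-|x-y_i|/r}$. Set $u_0=S_0(L+1)u$, so that
\[
 (-\Delta-E)u_0=\Theta g+i\eta u+(1+E)(u-u_0).
\]
If $\zeta_i$ is supported in $U$, take $v=\zeta_iu_0$ and use \eqref{eq:hom} with the weight $m_i$. This gives
\[
 \|\zeta_iu\|_\sharp\le Cr^{-3/8}\|u\|_{m_i}+Cr^{5/8}\|g\|_{m_i}.
\]
Sum the fourth powers, using $m_i\le Crw_{y_i}$ and $\sum_im_i\le C$. The other indices $i$ contribute the last term of the lemma.
\end{proof}

For $t\in[0,1]$, obtain $\omega'$ from $\omega$ by resampling each site independently with probability $1-t$. A prime indicates evaluation at $\omega'$.

\begin{lemma}\label{lem:vertex}
Let $z$ be in the bulk, and let $\mathsf W$ be the identity or one of the $V_l$. Let $\cM=k^d\int a_i\,\mathsf Wb_j$, where $b_j=a_j'$ or $b_j=\overline{a_j'}$. Then, uniformly in $t$,
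\[
 \cM\la1,\qquad\operatorname{Var}\cM\la k^{1/6}.
\]
If $\mathsf W=V_l$, or if $\mathsf W$ is the identity and $i\ne j$, then $\E\cM=O(k^p)$ for every $p$.
\end{lemma}

\begin{proof}
The first bound follows from $\|a_j\|\la\eta^{-1/2}$. By the Combes--Thomas estimate, replacing $U$ by $B(kz,ck^{-1/4}/\eta)$ changes $\cM$ by $O(k^p)$. The coordinate reflections about $kz$ preserve this ball and the law of $(\omega,\omega')$. The reflection in the $l$th coordinate changes the signs of $\psi_{kz,l}$ and $V_l$, and preserves the other $\psi_{kz,j}$ and $V_j$. The point reflection treats the case $\mathsf W=V_l$, and the $i$th reflection treats the other case.

For the variance, take $b_j=a_j'$; the conjugate case is identical. Let
\[
 u=G\Theta\psi_{kz,i},\qquad u'=G'\Theta\psi_{kz,j},\qquad v=G\Theta\mathsf W\Theta u',\qquad v'=G'\Theta\mathsf W^*\Theta u .
\]
Then $\cM=k^d\int\Theta u\,\mathsf W\Theta u'$. Resample the pair $(\omega_x,\omega_x')$ at a site $x$. For every $g$,
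\[
 \int g\,\Theta(u^{(x)}-u)=-\int(A^{(x)}-A)\nabla u^{(x)}\cdot\nabla G\Theta g .
\]
In particular, $\|\Theta(u^{(x)}-u)\|\la\|\one_x\nabla u^{(x)}\|$ by \eqref{eq:gradG}. Using the same identity for $u'$, we find
\begin{align*}
 k^{-d}|\cM^{(x)}-\cM|\la{}&\|\one_x\nabla u^{(x)}\|\,\|\one_x\nabla v\|+\|\one_x\nabla u'^{(x)}\|\,\|\one_x\nabla v'\|\\
 &+\|\one_x\nabla u^{(x)}\|\,\|\one_x\nabla u'^{(x)}\| .
\end{align*}
The functions $u^{(x)}$ and $u'^{(x)}$ have the laws of $u$ and $u'$. The scalar Efron--Stein inequality therefore gives
\[
 \operatorname{Var}\cM\la k^{2d}\,\E\big[\eta^{-2}(I(u)+I(u'))+\eta^2(I(v)+I(v'))\big].
\]
By \eqref{eq:beyond}, uniformly in $y$,
\[
 \|u\|\la\eta^{-1/2},\qquad\|u\|_{w_y}\la1,\qquad\|v\|\la\eta^{-3/2},\qquad\|v\|_{w_y}\la\eta^{-1},
\]
and likewise for $u'$ and $v'$. All four functions are $O(k^p)$ in $L^2(\{\rho\le Cr\})$. Lemma~\ref{lem:L4} yields $I(u)+I(u')\la k^{1/6}$ and $I(v)+I(v')\la k^{1/6}\eta^{-4}$, which proves the variance bound.
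\end{proof}

We now show that the velocity decorrelates. Fix $s$ so small that a deterministic quantity which is $\la k^\varsigma$ is also $O(K^{-1})$. We shall use the bound
\begin{equation}\label{eq:average}
 \int_1^2\|G\Xi\|_{\HS}^2\,dE\le C|U|/\eta\qquad\text{for }\Xi=S^J\text{ or }S_0^J .
\end{equation}
It follows from the spectral theorem and $\|\Xi\|_{\HS}^2\le C|U|$.

\begin{proposition}\label{prop:kubo}
For each $j$,
\[
 \int_1^2\E\,\|G\Theta V_j\Theta G\|_{\HS}^2\,dE\le CK^{-1/2}|U|\eta^{-3}.
\]
\end{proposition}

\begin{proof}
Let $\mathcal B$ be a real-bilinear form, and put $\Phi(t)=\E\,\mathcal B(X,X')$. Expanding $X$ in Walsh functions gives
\begin{equation}\label{eq:walsh}
 \Phi(0)=\mathcal B(\E X,\E X),\qquad\Phi'(t)=\tfrac14\sum_z\E\,\mathcal B(\D_zX,\D_zX').
\end{equation}
The sum has $O(|U|k^{-d})$ nonzero terms, and $k^{-d}=(K\eta)^{-1}$.

\emph{Step 1: reduction to the mean resolvent.} Take $\mathcal B(X,X')=\tr(\im X\,V_j\im X'\,V_j^*)$. Since $\im X=\eta\,\Theta G^*G\Theta$, we have
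\[
 \Phi(1)=\eta^2\,\E\|G\Theta V_j\Theta G\|_{\HS}^2,\qquad|\Phi(0)|\le\|(\E X)V_j\|_{\HS}^2 .
\]
By Lemma~\ref{lem:dipole}, for $z$ in the bulk, $\mathcal B(\D_zX,\D_zX')$ is a finite sum of products $PP'\cM\cM$, up to an error $\la k^\varsigma$. Each factor $\cM$ is as in Lemma~\ref{lem:vertex} with $\mathsf W=V_j$, or is the conjugate of such a quantity. By that lemma, the expectation is $\la k^\varsigma$. The other sites form a fraction $O(k^{1/4})$, and each contributes $\la1$. Therefore
\begin{equation}\label{eq:drude}
 \Phi(1)\le\|(\E X)V_j\|_{\HS}^2+CK^{-1}|U|/\eta .
\end{equation}

\emph{Step 2: the mean resolvent is small.} Now take for $\mathcal B$ the Hilbert--Schmidt inner product. Then $\Phi$ is a polynomial with nonnegative coefficients, so
\[
 \E\|X\|_{\HS}^2\ge\Phi'(0)=\tfrac14\sum_z\|\E\D_zX\|_{\HS}^2 .
\]
At $t=0$ the media $\omega$ and $\omega'$ are independent. By Lemmas~\ref{lem:dipole} and~\ref{lem:vertex}, for $z$ in the bulk,
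\[
 \|\E\D_zX\|_{\HS}^2=k^{2d}\sum_{i,l}(\E P_{il})^2\|\E a_i\|^2\|\E a_l\|^2+O(K^{-1}).
\]
Since $\E P_{jj}>0$, it follows from \eqref{eq:average} that
\[
 \int_1^2k^{2d}\sum_{z\text{ in the bulk}}\|(\E X)\psi_{kz,j}\|^4\,dE\le C|U|/\eta .
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:coherent}
 \int_1^2k^d\sum_{z\text{ in the bulk}}\|(\E X)\psi_{kz,j}\|^2\,dE\le C|U|(k^d\eta)^{-1/2}=CK^{-1/2}|U|/\eta .
\end{equation}
Finally, $V_j=-(\pa_j\Theta)^*\Theta$, so
\[
 \|(\E X)V_j\|_{\HS}^2\le C\int_U\|(\E X)\psi_{y,j}\|^2\,dy .
\]
By \eqref{eq:smooth} and \eqref{eq:beyond}, we have $\|X\psi_{y,j}\|\la\eta^{-1/2}$ everywhere, and $\|X(\psi_{y,j}-\psi_{kz,j})\|\la k\eta^{-1/2}$ for $|y-kz|\le Ck$. Thus the integral in $y$ is at most $C$ times the integrand of \eqref{eq:coherent}, plus $CK^{-1}|U|/\eta$. Together with \eqref{eq:drude}, this proves the proposition.
\end{proof}

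\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
\emph{Step 1: a commutator bound.} Let $\Theta_L=((1+E)S)^J$ and $\mathsf H=\Theta_LG$, and work on the event of Lemma~\ref{lem:hom}. For $u=SF$ and $v=SF'$,
\[
 \langle[x_j,S]F,F'\rangle=\int(uA\nabla\bar v-\bar vA\nabla u)\cdot\mathbf e_j .
\]
Hence $\|[x_j,S]+2S_0\pa_jS_0\|\le Ck^{1/3}$. Also, $(1-(1+E)S)G$ is bounded and $\|S-S_0\|\le Ck^{1/3}$. So for every fixed product $\Xi$ of factors $(1+E)S$ and $(1+E)S_0$,
\[
 \|(1-\Xi)G\|+\|G(1-\Xi)\|\le Ck^{1/3}/\eta .
\]
Write $\approx$ for equality up to an operator $\mathcal R$ with $\int_1^2\|\mathcal R\|_{\HS}^2\,dE\le Ck^{2/3}|U|\eta^{-3}$. We have
\[
 [x_j,\mathsf H]=[x_j,\Theta_L]G+(1+\mathsf cG)\Theta_L[x_j,S](1+\mathsf cG),
\]
and the operators $\Theta_L$ and $[x_j,\Theta_L]$ have Hilbert--Schmidt norm $O(|U|^{1/2})$. Using \eqref{eq:average} for the left factor, and in the last step for the right factor, we obtain
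\begin{align*}
 [x_j,\mathsf H]&\approx\mathsf c^2G\Theta_L[x_j,S]G\approx-2\mathsf c^2G\Theta_LS_0\pa_jS_0G\\
 &\approx-\frac{2\mathsf c^2}{1+E}\,G\Theta_LS_0\pa_j\Theta^2G\approx-\frac{2\mathsf c^2}{(1+E)^2}\,G\Theta V_j\Theta G .
\end{align*}
Put $Z=\eta\mathsf H^2$. Since $\|\mathsf H\|\le C/\eta$, Proposition~\ref{prop:kubo} gives
\begin{equation}\label{eq:msd}
 \int_1^2\E\|[x,Z]\|_{\HS}^2\,dE\le CK^{-1/2}|U|\eta^{-3}.
\end{equation}

\emph{Step 2: a localized quasimode.} Fix a nonzero $\vartheta\in C_c^\infty(B(0,1))$ and put $\vartheta_y=\vartheta(\cdot-y)$. For every operator $\mathcal R$ we have $\int_{B(0,R/2)}\|\mathcal R\vartheta_y\|^2\,dy\le C\|\mathcal R\|_{\HS}^2$. By \eqref{eq:msd} and Markov's inequality, there is a deterministic $y\in B(0,R/2)$ such that, with probability $1-o(1)$, the functions $u_E=Z\vartheta_y$ satisfy
\[
 \int_1^2\big\||x-y|\,u_E\big\|^2\,dE\le CK^{-1/4}\eta^{-3}.
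\]
For any fixed $\theta\in C_c((1,2))$, the spectral theorem gives
\[
 \int_1^2\|(L-E)u_E\|^2\,dE\le C\eta,\qquad\int_1^2\|u_E\|^2\,dE\ge\frac c\eta\|\theta(L)\vartheta_y\|^2 .
\]
Since $\|S-S_0\|\to0$ and $\rho(y)\to\infty$, the last norm tends to $\|\theta(-\Delta_{\R^d})\vartheta\|$, which is positive if $\theta\ne0$. Comparing the three integrals, we find $E\in[1,2]$ and $u$ with
\[
 \|u\|=1,\qquad\|(L-E)u\|\le C\eta,\qquad\big\||x-y|u\big\|\le CK^{-1/8}/\eta .
\]
Let $r_1=K^{-1/16}/\eta$. By Caccioppoli's inequality, the $H^1$ norm of $u$ outside $B(y,r_1)$ is $O(K^{-1/16})$. Multiplying by a cutoff at scale $r_1$, we obtain $u_1\in H_0^1(B(y,2r_1))$ with
\begin{equation}\label{eq:quasi}
 \|u_1\|\ge\tfrac12,\qquad\|(L-E)u_1\|_{H^{-1}(\R^d)}\le C\eta .
\end{equation}
The existence of such a pair $(E,u_1)$ does not refer to $U$. By stationarity, we may translate $y$ by any vector of $k\Z^d$.

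\emph{Step 3: a trapped wave.} Put $R'=K^{-1/32}/\eta$, and choose $k$ so that
\[
 \eps=k/R'=k^{d+1+31s/32}.
\]
If $s$ is small, then $CR'^2\le\eps^{-2d/(d+1)-\delta}$ for any fixed $C$ and all small $\eps$. Place $y$ within $Ck$ of the center of $R'B$, and let $L$ now act in $R'\Om$. Note that $r_1=o(R')$.

Take $\theta\in C_c^\infty((\frac12,3))$ equal to $1$ near $[1,2]$, and set $u_2=\theta(L)u_1$. By \eqref{eq:quasi},
\[
 \|u_2-u_1\|+\|(L-E)u_2\|\le C\eta .
\]
By finite speed of propagation, $u_2$ and $Lu_2$ are $O(k^p)$ in $L^2$ outside $R'B$, for every $p$. Local $H^2$ estimates have constants polynomial in $1/k$. Hence $\nabla u_2$ is also $O(k^p)$ in $L^2(R'\pa\Om)$.

Let $v$ be $u_2(R'\,\cdot)$, normalized in $L^2(\Om)$. Put $\mu=R'\sqrt E$ and $\Sigma=\sqrt{\cL_\eps}$. Then $v\in\cA_{\eps,N}$ and
\[
 \|(\Sigma-\mu)v\|\le CR'\eta=CK^{-1/32}.
\]
The wave $u_\eps=\mu^{-1}e^{it\Sigma}v$ has energy $2+o(1)$, and
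\begin{equation}\label{eq:duhamel}
 u_\eps(t)=\frac{e^{it\mu}v}{\mu}+i\int_0^te^{i(t-t')\mu}\,\tilde u(t')\,dt',\qquad\tilde u(t)=\mu^{-1}e^{it\Sigma}(\Sigma-\mu)v .
\end{equation}
Here $\tilde u$ solves \eqref{eq:wave} and has energy $O(K^{-1/16})$. It follows that
\[
 \|\pa_tu_\eps(t)\|_{L^2(\Om\setminus B)}\le C(1+t)K^{-1/32}.
\]
Since $K^{-1}$ is a positive power of $\eps$, this proves the first assertion.

Finally, suppose that $\cO\cap B=\emptyset$ and that the upper bound in \eqref{eq:obs} holds for $\tilde u$. The first term in \eqref{eq:duhamel} has negligible gradient on $\pa\Om$. Hence the middle member of \eqref{eq:obs} for $u_\eps$ is $O_T(K^{-1/16})$. For small $\eps$, this contradicts the lower bound.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKM} S. Armstrong, T. Kuusi, and J.-C. Mourrat, \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}, Springer, 2019.
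\bibitem{ABR} M. Avellaneda, C. Bardos, and J. Rauch, \emph{Contr\^olabilit\'e exacte, homog\'en\'eisation et localisation d'ondes dans un milieu non-homog\`ene}, Asymptotic Anal. 5 (1992).
\bibitem{BLR} C. Bardos, G. Lebeau, and J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. 30 (1992).
\bibitem{BG} A. Benoit and A. Gloria, \emph{Long-time homogenization and asymptotic ballistic transport of classical waves}, arXiv:1701.08600.
\bibitem{BDH} A. Black, R. Drogin, and F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv:2506.06468.
\bibitem{BDL} N. Burq, B. Dehman, and J. Le Rousseau, \emph{Measure and continuous vector field at a boundary II: geodesics and support propagation}, arXiv:2407.02259.
\bibitem{Castro} C. Castro, \emph{Boundary controllability of the one-dimensional wave equation with rapidly oscillating density}, Asymptotic Anal. 20 (1999).
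\bibitem{DG} M. Duerinckx and A. Gloria, \emph{Large-scale dispersive estimates for acoustic operators: homogenization meets localization}, arXiv:2304.14046.
\bibitem{DGR} M. Duerinckx, A. Gloria, and M. Ruf, \emph{A spectral ansatz for the long-time homogenization of the wave equation}, arXiv:2303.07684.
\bibitem{GWW} J. Geng, S. Wang, and W. Wang, \emph{Uniform boundary observability for periodic waves, I: up to the $\eps^{-1}$ eigenvalue scale}, arXiv:2610.33547.
\bibitem{GL} P. G\'erard and \'E. Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. 71 (1993).
\bibitem{Her} F. Hern\'andez, \emph{Lecture notes on quantum diffusion and random matrix theory}, arXiv:2511.04380.
\bibitem{HZ} Z. Huang and J. Zhuge, \emph{Uniform boundary observability for periodic wave equations with low frequency exponent $4/3$}, arXiv:2611.04661.
\bibitem{KLS} C. Kenig, F. Lin, and Z. Shen, \emph{Estimates of eigenvalues and eigenfunctions in periodic homogenization}, J. Eur. Math. Soc. 15 (2013).
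\bibitem{KS} C. Kenig and Z. Shen, \emph{Homogenization of elliptic boundary value problems in Lipschitz domains}, Math. Ann. 350 (2011).
\bibitem{Lebeau} G. Lebeau, \emph{The wave equation with oscillating density: observability at low frequency}, ESAIM Control Optim. Calc. Var. 5 (2000).
\bibitem{LS} F. Lin and Z. Shen, \emph{Uniform boundary controllability and homogenization of wave equations}, J. Eur. Math. Soc. 24 (2022), and its erratum.
\bibitem{Lions} J.-L. Lions, \emph{Exact controllability, stabilization and perturbations for distributed systems}, SIAM Rev. 30 (1988).
\bibitem{Miller} L. Miller, \emph{Resolvent conditions for the control of unitary groups and their approximations}, J. Spectr. Theory 2 (2012).
\bibitem{PMT} D. Paulin, L. Mackey, and J. A. Tropp, \emph{Efron--Stein inequalities for random matrices}, Ann. Probab. 44 (2016).
\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
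\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.
\end{thebibliography}

\end{document}
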